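\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,algorithm,algpseudocode,xspace}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\textsf{OPT}\xspace}
\newcommand{\alg}{\textsf{ALG}\xspace}
\newcommand{\mlsc}{\textsf{MLSC}\xspace}
\newcommand{\sop}{\textsf{SOP}\xspace}
\newcommand{\gst}{\textsf{GST}\xspace}
\newcommand{\search}{\textsf{SEARCH}\xspace}

\title{Minimum Latency Submodular Cover without Tree Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
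In Minimum Latency Submodular Cover (\mlsc) we are given a rooted metric on $n$ vertices and $m$ monotone submodular functions, and we seek a path from the root on which the sum of the functions' cover times is smallest. Im, Nagarajan and van der Zwaan gave an $O(\log\frac1\eps\cdot\log^{2+\delta}n)$-approximation, where $\eps$ bounds the non-zero marginal values from below. We give a deterministic polynomial time algorithm with ratio $O(\log\frac1\eps\cdot\log\min\{n,m/\eps\})$.

For Group Steiner Tree with $k$ groups in a general graph, the ratio is $O(\log k\cdot\log\min\{n,k\})$. This improves the $O(\log k\cdot\log^2n)$ bound of Garg, Konjevod and Ravi, and is within a factor $O(\log\log k)$ of the known conditional hardness.

Both results follow from a polynomial time $O(\log n)$-approximation for Submodular Orienteering, which holds in directed graphs and does not violate the length bound. This ratio was previously known only in quasi-polynomial time. We also obtain an adaptive $O(\log\frac1\eps\cdot\log n)$-approximation for stochastic \mlsc.
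\end{abstract}

\section{Introduction}

Suppose that several users watch the same sequence of items, that each is satisfied once a submodular valuation reaches its maximum, and that moving between two items takes time. The Minimum Latency Submodular Cover problem, introduced by Im, Nagarajan and van der Zwaan~\cite{INZ}, asks for the sequence with the least total waiting time. It contains Submodular Ranking~\cite{AG}, where all moves take equally long, and Group Steiner Tree~\cite{GKR}, where there is one user with a coverage valuation.

The polynomial time algorithms with polylogarithmic ratios for these metric problems lose three logarithmic factors. One comes from covering, one from embedding the metric into a tree, and one from solving the problem on the tree. Only two are accounted for by hardness results, and only two are needed in quasi-polynomial time. In this paper we show that two suffice in polynomial time.

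\subsection{Problem Definitions}

All set functions below are non-negative, monotone and submodular, and are given by value oracles. We write $n=|V|$. When a walk appears as the argument of a set function, it stands for its set of vertices.

\medskip\noindent
\textbf{Minimum Latency Submodular Cover (\mlsc):} The input is a symmetric metric $(V,d)$, a root $r$, functions $f_1,\dots,f_m:2^V\to[0,1]$ with $f_i(V)=1$, and a number $\eps\in(0,1]$ such that every non-zero marginal value of every $f_i$ is at least $\eps$. On a path starting at $r$, the \emph{cover time} of $f_i$ is the distance travelled until the visited set has $f_i$-value one. We minimize the sum of the cover times. Throughout, $\alpha:=1+\ln\frac1\eps$.

\medskip\noindent
\textbf{Submodular Orienteering (\sop):} The input is a distance function $d$ on $V$ that obeys the triangle inequality but need not be symmetric, vertices $r$ and $r'$, a bound $B\ge d(r,r')$, and a function $g$ on $V$. A walk from $r$ to $r'$ is \emph{feasible} if its length is at most $B$. We maximize $g$ over feasible walks. A directed graph gives such an instance by taking shortest path distances, truncated at $B+1$.

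\medskip\noindent
\textbf{Group Steiner Tree (\gst) and its relatives:} Given a rooted metric and $k$ groups of vertices, \gst asks for a shortest tree that contains the root and meets every group. In \emph{Polymatroid Steiner Tree} the tree must attain the full value $k$ of an integer valued function. \emph{Latency Covering Steiner Tree} is the case of \mlsc with $f_i(S)=\min\{1,|S\cap g_i|/k_i\}$ for groups $g_i$ and requirements $k_i$. \emph{Latency Group Steiner Tree} is the case where all $k_i=1$.

\medskip\noindent
\textbf{Stochastic \mlsc:} Each vertex $v$ holds an independent random element $X_v$ of a finite set $\Delta$. Its distribution is given explicitly, and its value is revealed when $v$ is visited. The functions $f_i$ are defined on $\Delta$, and a vertex set $T$ has value $f_i(X_T)$, where $X_T=\{X_v:v\in T\}$. We assume that $f_i(X_V)=1$ always. A policy may choose each vertex based on its earlier observations. We minimize the expected sum of cover times.

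\subsection{Our Results and Techniques}

Our main result is the following.

\begin{theorem}\label{thm:mlsc}
\mlsc has a deterministic polynomial time approximation algorithm with ratio
$$O\Big(\big(1+\log\tfrac1\eps\big)\cdot\log\big(1+\min\{n,m/\eps\}\big)\Big).$$
\end{theorem}

This improves the main theorem of~\cite{INZ} by a factor of at least $\log^{1+\delta}n$. It also improves the bounds for well-studied special cases.

\begin{corollary}\label{cor:special}
The following ratios are attained deterministically in polynomial time, in general metrics.
\begin{enumerate}
\item $O(\log k\cdot\log\min\{n,k\})$ for \gst and Polymatroid Steiner Tree, where $k\ge2$.
\item $O(\log\min\{n,m\})$ for Latency Group Steiner Tree with $m\ge2$ groups.
\item $O((1+\log\max_ik_i)\cdot\log n)$ for Latency Covering Steiner Tree.
\end{enumerate}
\end{corollary}

\gst has no $O(\log^{2-\delta}k)$-approximation for any fixed $\delta>0$, unless NP has quasi-polynomial Las Vegas algorithms~\cite{HK}. If the Projection Games Conjecture holds and $\mathrm{NP}\not\subseteq\bigcap_{\delta>0}\mathrm{ZPTIME}(2^{n^\delta})$, it has no $o(\log^2k/\log\log k)$-approximation~\cite{GLL}. Under these assumptions, Theorem~\ref{thm:mlsc} cannot be improved in general by more than a doubly logarithmic factor. We do not close that remaining gap.

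We use the reduction from \mlsc to \sop given in~\cite{INZ}. The improvement comes from a new algorithm for \sop.

\begin{theorem}\label{thm:sop}
There is a deterministic polynomial time algorithm for \sop whose output is a feasible walk $P$ with the following property. For every integer $q\ge2$ and every feasible walk $P^*$ with at most $q$ arcs,
$$g(P)\ \ge\ \frac{g(P^*)}{76\lceil\log_2q\rceil}.$$
In particular, it is an $O(\log n)$-approximation algorithm.
\end{theorem}

To prove this, we arrange all partial walks in a tree in which each step down gains one unit of value. Two partial walks get the same \emph{color} if they have the same depth, endpoint and rounded length. They then have the same continuations. By submodularity, exchanging one for the other loses at most as many units as there are steps back to their common ancestor. The task is to explore polynomially many nodes of the tree while keeping the total loss from exchanges small.

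One can keep the loss logarithmic by remembering one ancestor at each of the dyadic scales, as Recursive Greedy~\cite{CP} in effect does. An ancestor costs $\Theta(\log n)$ bits, so this takes quasi-polynomial time. We instead give the ancestors codewords of variable length, with $O(\log n)$ bits for all scales together. A subproblem with a long codeword is allowed to reach only a few colors. If it reaches more, we abort it and restart it under a shorter codeword, and we close those colors to its competitors. Closing colors ensures that few subproblems are aborted, so there are enough short codewords for them. A competitor that meets a closed color is exchanged for a walk that has received a shorter codeword.

The exchanges are paid for by a potential that weights each digit by its age. Since only logarithmically many digits are stored, the potential grows at a logarithmic rate, and this rate is the approximation ratio.

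Our last result concerns stochastic \mlsc, for which a polylogarithmic approximation was asked for in~\cite{INZ}.

\begin{theorem}\label{thm:stoch}
Stochastic \mlsc has a randomized polynomial time adaptive policy whose expected cost is $O((1+\log\frac1\eps)\cdot\log n)$ times that of an optimal adaptive policy.
\end{theorem}

The proof combines Theorem~\ref{thm:sop} with the framework of~\cite{INZ} and the known adaptivity gap of stochastic probing~\cite{GNS,BSZ}.

\subsection{Previous Work}

Garg, Konjevod and Ravi~\cite{GKR} rounded a linear program for \gst on trees. With the embedding of~\cite{FRT}, their method gives ratio $O(\log k\log^2n)$, which to our knowledge has remained the best polylogarithmic ratio in polynomial time for general graphs. In quasi-polynomial time one can obtain $O(\log^2k/\log\log k)$~\cite{GLL,GN}. Calinescu and Zelikovsky~\cite{CZ} extended the greedy algorithm of~\cite{CEK} to polymatroids. This yields a walk for symmetric \sop that has a constant fraction of the optimal value and exceeds the length bound by a factor $O(\log^{2+\delta}n)$. That is the subroutine used in~\cite{INZ}, where an $O(\log^2n)$-approximation for Latency Covering Steiner Tree is also proved. Adaptive versions of \mlsc with explicitly listed scenarios are studied in~\cite{NKN,TGN}.

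For \sop with a hard length bound, Chekuri and P\'al~\cite{CP} obtained a logarithmic ratio in quasi-polynomial time. In polynomial time, Rohwedder and Zenklusen~\cite{RZ} recently obtained $O(n^\delta)$ for every fixed $\delta>0$, and Rohwedder~\cite{R} improved this to $2^{O(\sqrt{\log n\log\log n})}$. Under the assumptions of~\cite{GLL}, no ratio $o(\log n/\log\log n)$ is possible~\cite{CRSVZ}.

The paper~\cite{R} is the closest to ours. It also measures progress by value, moves the length bound into the state space, and saves time by limiting the overlap between subproblems. It does so by partitioning the graph, and loses a polylogarithmic factor at each level of its recursion. Our subproblems may overlap, and our losses at different levels add up instead of multiplying. The use of excess length to meet the bound $B$ exactly comes from work on additive orienteering~\cite{BCKLMM,BBCM}.

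\subsection{Organization}

Section~\ref{sec:search} presents the search algorithm, which does not involve submodular functions and is the main technical part of the paper. Section~\ref{sec:sop} applies it to \sop. Sections~\ref{sec:mlsc} and~\ref{sec:stoch} treat \mlsc and stochastic \mlsc, and use only the statement of Theorem~\ref{thm:sop} from the earlier sections.

\section{Searching a Colored Tree}\label{sec:search}

Let $\ell=2^D$ for an integer $D\ge1$. We consider a rooted tree $\cT$ of depth at most $\ell$, whose nodes are colored with $N$ colors. Nodes of the same color have the same depth, and siblings have different colors. The tree may be exponentially large. We access it through an oracle that lists the children of a node and their colors. For nodes $x,y$ of depth $t$ whose lowest common ancestor has depth $s$, let $\dist(x,y):=t-s$.

\begin{definition}
A \emph{guide} is a real function $h$ on the nodes of $\cT$ such that:
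\begin{enumerate}
\item[(G1)] $h(y)\ge h(x)-\dist(x,y)$ whenever $x$ and $y$ have the same color;
\item[(G2)] every node $x$ of depth less than $\ell$ with $h(x)\ge\ell$ has a child $y$ with $h(y)\ge h(x)$;
\item[(G3)] the root has $h$-value at least $18D\ell$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:search}
There is a deterministic algorithm that takes $(N\ell)^{O(1)}$ steps on every such tree, and that finds a node of depth $\ell$ whenever $\cT$ has a guide. The algorithm has no access to the guide.
\end{theorem}

\subsection{Items and Names}

Let $A:=\max\{3,\lceil N^{1/D}\rceil\}$. A \emph{word} is a string over the digits $0,\dots,A-1$. Since $A^D\ge N$, we can write each color as a word of exactly $D$ digits. For $0\le j\le D$, we partition the depths $\{0,\dots,\ell-1\}$ into \emph{level-$j$ blocks} of $2^j$ consecutive integers.

An \emph{item} $z=(x;w_{D-1},\dots,w_0)$ consists of a node $x$ of depth $t<\ell$ and $D$ words. It has the depth and the color of $x$. Its \emph{level-$j$ name} consists of the level-$j$ block containing $t$ and the words $w_{D-1},\dots,w_j$. Thus all items have the same level-$D$ name. The \emph{potential} and the \emph{level-$j$ signature} of $z$ are
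$$\Phi(z):=\sum_{i=0}^{D-1}|w_i|\cdot\big(2^i+(t\bmod 2^i)\big),\qquad
\sig_j(z):=\big(\text{color of }x,\ \lfloor\Phi(z)/2^j\rfloor\big).$$
One may think of $2^i+(t\bmod2^i)$ as the age of the digits in $w_i$.

The initial item $z_0$ consists of the root with every word equal to $\mathtt0$. Every other item is created from a \emph{predecessor} $z$ by one of two operations. An operation at level $j$ leaves the words $w_i$ with $i>j$ unchanged.

\medskip\noindent
\textbf{Advance.} Let $y$ be a child of $x$, where $t+1<\ell$. The level of the operation is $j=\nu(t+1)$, where $\nu(s)$ is the largest integer such that $2^{\nu(s)}$ divides $s$. Let $w_{-1}$ denote the color of $y$. The new item has node $y$ and words
$$w'_j=\mathtt1\,\mathtt1^{|w_j|}\,\mathtt0\,w_j\,w_{j-1},\qquad w'_i=\mathtt0\,w_{i-1}\quad(0\le i<j).$$
Note that $w'_j$ determines both $w_j$ and $w_{j-1}$.

\medskip\noindent
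\textbf{Promotion at level $j$ with index $u$.} Here $u$ is a word with $|w_j|-8$ digits. The new item has the same node $x$ and words
$$w'_j=\mathtt2\,u,\qquad w'_i=\mathtt0\,w_i\quad(0\le i<j).$$
So $w'_j$ is seven digits shorter than $w_j$.

\medskip
For an item other than $z_0$, the lowest word that does not begin with $\mathtt0$ tells us the level and the type of the operation that created it.

\subsection{The Algorithm}

We run $\search(D,\{0,\dots,\ell-1\},\{z_0\},A^{4D})$, given as Algorithm~\ref{alg:search}. At any moment at most one call of each level is active, so we index its variables by its level. The level-$j$ call has a budget $b_j$. It keeps a set $S_j$ with one item for each level-$j$ signature touched during the call. If $j\ge1$, it also keeps a set $Z_{j-1}$ of \emph{closed} level-$(j-1)$ signatures.

To \emph{abort} the level-$i$ call is to cancel it together with the active calls of lower levels. Control passes to its caller, which can still read $S_i$. One iteration of the while loop is called a \emph{pass}.

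\begin{algorithm}[ht]\caption{$\search(j,I,X,b)$}\label{alg:search}
\textbf{INPUT}: A level $j$; a non-empty set $X$ of items with a common level-$j$ name, whose block is $I$; a budget $b$.
\begin{algorithmic}[1]
\State $S_j\gets\emptyset$, $b_j\gets b$.
\If{$j=0$}
 \State Let $z$ be the item in $X$.\label{ln:single}
 \State If $\sig_i(z)\in Z_i$ for some $0\le i<D$, \textbf{return} $\emptyset$.\Comment{$z$ is \emph{blocked by} $Z_i$}
 \State For $0\le i\le D$, add $z$ to $S_i$ unless $\sig_i(z)$ is already represented there.\Comment{$z$ is \emph{touched}}
 \State If $|S_i|>b_i$ for some $i$, \textbf{abort} the call of the highest such level $i$.\label{ln:abort}
 \State If the node of $z$ has a child of depth $\ell$, output that child and stop the whole algorithm.\label{ln:stop}
 \State \textbf{return} the advances of $z$ to all children of its node.
\EndIf
\State $Y\gets\emptyset$.
\For{each of the two halves $J$ of $I$, in increasing order}
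 \State $Q\gets Y\cup\{z\in X:\text{the depth of $z$ lies in }J\}$, then $Y\gets\emptyset$.
 \While{$Q\ne\emptyset$}
  \State Let $k$ be the largest value of $|w_{j-1}|$ in $Q$, and set $Z_{j-1}\gets\emptyset$.
  \For{each word $w$ of length $k$ that occurs as $w_{j-1}$ in $Q$}
   \State Remove from $Q$ the set $X'$ of items with $w_{j-1}=w$.
   \State Call $\search(j-1,J,X',\,b\cdot A^{9-k})$. If it returns, add its output to $Y$.
   \If{the call was aborted}
    \State Choose a word $u$ with $k-8$ digits that has not been chosen in this pass.\label{ln:index}
    \State Promote every item of $X'\cup S_{j-1}$ at level $j-1$ with index $u$; add the results to $Q$.
    \State $Z_{j-1}\gets Z_{j-1}\cup\{\sig_{j-1}(z):z\in S_{j-1}\}$.
   \EndIf
  \EndFor
 \EndWhile
\EndFor
\State \textbf{return} $Y$.
\end{algorithmic}
\textbf{OUTPUT}: A set of items of depth $\max I+1$.
\end{algorithm}

\subsection{Analysis}

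We first check that the algorithm is well defined. The \emph{name} of a level-$j$ call is the level-$j$ name of its input items.

\begin{proposition}\label{prop:names}
Every item that is blocked or touched during a level-$j$ call has the level-$j$ name of that call. No two calls of the same level have the same name.
\end{proposition}
\begin{proof}
Promotions made during the call have level less than $j$. So do advances between two depths of its block. Neither changes the level-$j$ name, which proves the first statement. A promotion creates a word shorter than those of the current pass. Hence, within one half of one call, each word $w$ gives rise to at most one sub-call. The second statement follows by induction from level $D$ downwards.
\end{proof}

\begin{lemma}\label{lem:aborts}
Consider a pass with word length $k$ in a call with budget $b$. The number of sub-calls aborted in this pass is at most $2b$, and is less than $2A^{k-9}$. Hence aborts occur only when $k\ge9$, and a word $u$ is always available in Line~\ref{ln:index}.
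\end{lemma}
\begin{proof}
Let $j$ be the level of the call, and consider the moment when one of its sub-calls is aborted. Since Line~\ref{ln:abort} chooses the highest level, $|S_j|\le b$. A level-$(j-1)$ signature determines a level-$j$ signature, and this map is at most two-to-one. So the items touched during the call have at most $2b$ different level-$(j-1)$ signatures.

Each aborted sub-call of the pass touched more than $bA^{9-k}$ such signatures, and in particular at least one. These sets of signatures are disjoint: each is added to $Z_{j-1}$, and an item whose signature is in $Z_{j-1}$ is not touched. This gives both bounds. The last statement holds because $A\ge3$.
\end{proof}

The next lemma shows that names identify ancestors. Its case $i=0$ says that a level-$0$ name determines the item, which justifies Line~\ref{ln:single}.

\begin{lemma}\label{lem:ancestor}
Let $z,\tilde z$ be items created by the algorithm that have the same level-$i$ name, with block $J$. Then their nodes have the same ancestor at depth $\max\{0,\min J-2^i+1\}$. In particular, if the nodes have equal depth, their distance is less than $2^{i+1}$.
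\end{lemma}
\begin{proof}
We use induction on the sum of the times at which the two items were created. Suppose that one of them was created by an operation of level less than $i$. Then its predecessor has the same level-$i$ name and the same ancestor at the stated depth, and the induction hypothesis applies.

Otherwise, in both items all words below level $i$ begin with $\mathtt0$. The other words agree. So either both items are $z_0$, and there is nothing to prove, or both were created by operations of the same type and the same level $j\ge i$.

\emph{Promotions.} By Proposition~\ref{prop:names}, the level-$(j+1)$ name of the items identifies the call that made the promotions. Their level-$j$ block identifies the half. The length of their level-$j$ word identifies the pass, and the index in that word identifies the aborted sub-call. Both predecessors therefore have the level-$j$ name of that sub-call. Their words at levels $i,\dots,j-1$ are obtained by deleting a leading $\mathtt0$, so these agree too. Thus the predecessors have the same level-$i$ name. They have the same nodes as $z$ and $\tilde z$, and the induction hypothesis applies.

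\emph{Advances.} Both depths are multiples of $2^j$ and lie in $J$, so both equal $t:=\min J$. The words at levels $i$ and above determine the words $w_{D-1},\dots,w_{i-1}$ used in the advance. If $i\ge1$, the predecessors thus have the same level-$(i-1)$ name, whose block starts at $t-2^{i-1}$. By induction they share an ancestor at depth $\max\{0,t-2^i+1\}$, as required. If $i=0$, the predecessors have the same level-$0$ name, and hence the same node by induction. The two children have the same color $w_{-1}$, so they are equal.
\end{proof}

We now bound the changes in the potential. For $0\le t<\ell$ define
$$\Gamma(t):=\sum_{s=1}^t\big(14D+3\cdot2^{\nu(s)}\big).$$
Since $\sum_{s=1}^{\ell-1}2^{\nu(s)}=D\ell/2$, we have $\Gamma(\ell-1)\le15.5D\ell$.

\begin{lemma}\label{lem:potential}
The operations performed by the algorithm satisfy the following.
\begin{enumerate}
\item[(a)] An advance from depth $t$ raises the potential by at most $\Gamma(t+1)-\Gamma(t)$.
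\item[(b)] A promotion at level $j$ lowers the potential by at least $5\cdot2^j$.
\end{enumerate}
Consequently every item has potential less than $17D\ell$, and the level-$D$ call is never aborted.
\end{lemma}
\begin{proof}
(a) Let $z$ be advanced to $z'$ at level $j=\nu(t+1)$, and let $W:=\sum_{i=0}^{D-1}|w_i|$ be the number of digits in $z$. The level-$0$ call for $z$ has budget $A^{4D}\prod_iA^{9-|w_i|}=A^{13D-W}$. It touched $z$ and was not aborted, so $W\le13D$.

Write $a_i:=2^i+(t\bmod2^i)$. For $i>j$, the weight of level $i$ at depth $t+1$ is $a_i+1$. For $i\le j$ that weight is $2^i$, and $a_i+1=2^{i+1}$. Therefore
\begin{align*}
\Phi(z')&=\sum_{i>j}|w_i|(a_i+1)+2^j\big(2|w_j|+|w_{j-1}|+2\big)+\sum_{0\le i<j}2^i\big(|w_{i-1}|+1\big)\\
&=\sum_{i=0}^{D-1}|w_i|(a_i+1)+|w_{-1}|+3\cdot2^j-1\ \le\ \Phi(z)+13D+D+3\cdot2^j.
\end{align*}

(b) The seven digits removed at level $j$ have total weight at least $7\cdot2^j$. The digits added at the lower levels have total weight less than $2^{j+1}$.

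Since $\Phi(z_0)=\ell-1$, every item has potential less than $\ell+\Gamma(\ell-1)\le17D\ell$. So there are at most $17DN\le27^DA^D\le A^{4D}$ level-$D$ signatures, and $|S_D|$ never exceeds its budget.
\end{proof}

\begin{lemma}\label{lem:time}
On every tree, the algorithm takes $(N\ell)^{O(1)}$ steps.
\end{lemma}
\begin{proof}
Say that a call is \emph{funded} if its budget is at least one. A level-$j$ call has budget
$$A^{4D+9(D-j)-\sum_{i\ge j}|w_i|}.$$
So the name of a funded call has at most $D$ words and at most $13D$ digits. There are fewer than $2\ell$ blocks. By Proposition~\ref{prop:names}, the number of funded calls is at most $M:=2\ell(A+1)^{14D}$. Every budget is also at most $M$. Since $(A+1)^D\le(4N^{1/D})^D=\ell^2N$, the number $M$ is polynomial.

Words have fewer than $17D\ell$ digits by Lemma~\ref{lem:potential}, so a call has at most $34D\ell$ passes. By Lemma~\ref{lem:aborts}, a pass has at most $2M$ aborted sub-calls. If it has any, then $1\le|S_j|\le b_j$ and the caller is funded. Hence there are polynomially many aborts. Every touch causes an abort or occurs in a funded level-$0$ call. So the number $T$ of touches is polynomial, and at most $TN$ items are created by advances.

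It remains to bound the number of promoted items. Within one call, items enter $Q$ from $X$, from advances, and from the sets $S_{j-1}$; replacing $X'$ by its promotions does not enlarge $Q$. The sets $S_{j-1}$ of different sub-calls come from different touches. Thus $|Q|\le|X|+T(N+1)$. By induction on the level, every input set has at most $1+DT(N+1)$ items. So each abort creates polynomially many items. Finally, each call has a non-empty input and its own name, so there are at most $D+1$ times as many calls as items.
\end{proof}

Now fix a guide $h$. An item $z$ with node $x$ of depth $t$ is \emph{good} if
$$h(x)\ \ge\ \Phi(z)+\ell+\Gamma(\ell-1)-\Gamma(t).$$
The item $z_0$ is good by (G3). A promotion of a good item is good by Lemma~\ref{lem:potential}(b). The following key lemma says that a call cannot lose all its good items on its own.

\begin{lemma}\label{lem:key}
Suppose that a level-$j$ call has a good item in its input and returns. Then either it returns a good item, or during the call a good item is blocked by $Z_i$ for some $i\ge j$.
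\end{lemma}
\begin{proof}
We use induction on $j$. Let $j=0$, and suppose that the good input $z$ is not blocked. Its node $x$ has $h(x)\ge\ell$, so by (G2) it has a child $y$ with $h(y)\ge h(x)$. Since the algorithm did not stop in Line~\ref{ln:stop}, the advance of $z$ to $y$ is returned. It is good by Lemma~\ref{lem:potential}(a).

Let $j\ge1$, and suppose that no good item is blocked by a set $Z_i$ with $i\ge j$ during the call. We show that if $Q$ contains a good item at the start of a half, then $Y$ contains a good item at the end of that half. Applying this to the two halves in turn proves the lemma.

Among the sub-calls for this half whose input contains a good item, consider the \emph{last} one. It was not aborted, because otherwise the promotion of that good item would be an input to a later sub-call. So it returned. If it returned a good item, we are done. Otherwise, by induction and our assumption, some good item $z$ was blocked by $Z_{j-1}$ during this sub-call.

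In that case an earlier aborted sub-call of the same pass had an item $z^*\in S_{j-1}$ with $\sig_{j-1}(z^*)=\sig_{j-1}(z)$. The promotion $z^{**}$ of $z^*$ was added to $Q$. Let $x$ and $x^*$ be the nodes of $z$ and $z^*$. They have the same color, and so the same depth. The items $z$ and $z^*$ have the same level-$j$ name by Proposition~\ref{prop:names}. Lemma~\ref{lem:ancestor} and (G1) give
$$h(x^*)\ \ge\ h(x)-2^{j+1}.$$
The equality of signatures and Lemma~\ref{lem:potential}(b) give
$$\Phi(z^{**})\ \le\ \Phi(z^*)-5\cdot2^{j-1}\ <\ \Phi(z)+2^{j-1}-5\cdot2^{j-1}\ =\ \Phi(z)-2^{j+1}.$$
Hence $z^{**}$ is good. Its word at level $j-1$ is shorter than those of the current pass, so it is an input to a sub-call in a later pass. This contradicts the choice of the last sub-call.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
The running time is given by Lemma~\ref{lem:time}. Suppose that a guide exists. The level-$D$ call has the good input $z_0$ and is never aborted. There is no set $Z_i$ with $i\ge D$. So if this call returned, Lemma~\ref{lem:key} would give an item of depth $\ell$, and no such item exists. The algorithm must therefore stop in Line~\ref{ln:stop}.
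\end{proof}

\section{Submodular Orienteering}\label{sec:sop}

We first solve a version of \sop with small integer lengths and a free endpoint, and then reduce the general problem to it.

\begin{lemma}\label{lem:integer}
Let $c$ be a non-negative integer distance function on $V$ that obeys the triangle inequality, with $c(v,v)=0$. Let $a\in V$, an integer $L\ge0$, a number $\theta>0$, and $\ell=2^D\ge2$ be given. Suppose that some walk from $a$ has at most $\ell$ arcs, $c$-length at most $L$, and value at least $19D\ell\theta$. Then we can find a walk from $a$ with $c$-length at most $L$ and value at least $\ell\theta$. The number of steps is polynomial in $n$, $L$ and $\ell$, whether or not the supposition holds.
\end{lemma}
\begin{proof}
For a sequence $x=(v_0,\dots,v_t)$, let $x_s$ be its prefix $(v_0,\dots,v_s)$ and let $c(x)$ be its length. The nodes of $\cT$ are the sequences with $v_0=a$, $t\le\ell$ and $c(x)\le L$ such that, for all $1\le s\le t$,
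\begin{equation}\label{eq:node}
g(x_s)\ge s\theta,\qquad\text{and}\qquad v_s=v_{s-1}\ \text{ if }\ g(x_{s-1})\ge s\theta.
\end{equation}
Thus a walk waits at its current vertex for as long as it has surplus value. The parent of $x$ is $x_{t-1}$, and the color of $x$ is $(t,v_t,c(x))$. There are at most $(\ell+1)n(L+1)$ colors, and siblings have different colors. Any node of depth $\ell$ is a walk of the required kind. By Theorem~\ref{thm:search}, it suffices to exhibit a guide.

A \emph{continuation} of $x$ is a possibly empty sequence $P=(u_1,\dots,u_p)$ with $c(v_t,u_1,\dots,u_p)\le L-c(x)$. Define
$$h(x):=\max\Big\{\frac{g(x\cup P)}{\theta}-p\ :\ P=(u_1,\dots,u_p)\text{ is a continuation of }x\Big\}.$$
The supposed walk shows that $h(\text{root})\ge19D\ell-\ell\ge18D\ell$, which is (G3).

\medskip\noindent\emph{Property (G1).}
Let $x=(v_0,\dots,v_t)$ and $y$ have the same color, and let $x_s$ be their lowest common ancestor. They have the same continuations. For a continuation $P$, put $U:=P\cup\{v_t\}$. Then $g(y\cup P)\ge g(x_s\cup U)$, so it is enough to prove
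$$g(x\cup P)-g(x_s\cup U)\ \le\ (t-s)\theta.$$
If all vertices of $x$ after position $s$ equal $v_t$, the left side is zero. Otherwise, let $i\ge s+2$ be the last index with $v_i\ne v_{i-1}$. By~\eqref{eq:node}, $g(x_{i-1})<i\theta\le t\theta$. Also $g(x_s)\ge s\theta$, and $x\cup P=x_{i-1}\cup U$ as sets. Submodularity gives
$$g(x_{i-1}\cup U)-g(x_s\cup U)\ \le\ g(x_{i-1})-g(x_s)\ \le\ (t-s)\theta.$$

\noindent\emph{Property (G2).}
Let $x$ have depth $t<\ell$ and $h(x)\ge\ell$. If $g(x)\ge(t+1)\theta$, the child that repeats $v_t$ has the same $h$-value. So assume that $t\theta\le g(x)<(t+1)\theta$, and let $P=(u_1,\dots,u_p)$ attain $h(x)$. Call $u_i$ \emph{useful} if $g(x\cup\{u_i\})\ge(t+1)\theta$. A vertex that is not useful has marginal value less than $\theta$ with respect to $x$.

If no vertex of $P$ were useful, we would have $h(x)\le g(x)/\theta<t+1\le\ell$. So let $u_i$ be the first useful vertex. By the triangle inequality, $y=(x,u_i)$ is a child of $x$, and $P'=(u_{i+1},\dots,u_p)$ is a continuation of $y$. Dropping $u_1,\dots,u_{i-1}$ loses at most $(i-1)\theta$ in value, and $P'$ has $i$ fewer terms than $P$. Hence $h(y)\ge h(x)$.
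\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sop}]
We describe polynomially many runs of Lemma~\ref{lem:integer}, each specified by some guesses. The algorithm tries all of them and outputs the best feasible walk that it finds. Fix $P^*$ and $q$. By shortcutting repeated vertices we may assume that $q\le\max\{2,n\}$. Guess $D=\lceil\log_2q\rceil$ and set $\ell=2^D$.

Let $\mu$ be the largest value $g(\{v\})$ among vertices for which $(r,v,r')$ is feasible. The algorithm includes these walks among its candidates, so we may assume that $g(P^*)>\mu$. By subadditivity, $g(P^*)\le n\mu$. We can therefore guess, among $O(\log n)$ numbers of the form $2^i\mu$, a number $G$ with $g(P^*)/4<G\le g(P^*)/2$. Set $\theta:=G/(19D\ell)$.

Guess the first vertex $v^*$ of $P^*$ at which the value of the prefix reaches $g(P^*)/2$. The piece of $P^*$ from $r$ to $v^*$ has value at least $G$. By subadditivity, so does the piece from $v^*$ to $r'$. The \emph{excess} of a piece is its length minus the distance between its ends. The two excesses sum to at most
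$$E:=B-d(r,v^*)-d(v^*,r').$$
Guess a piece whose excess is at most $E/2$, and let it run from $a$ to $a'$.

Define $\bar d(u,v):=d(u,v)+d(v,a')-d(u,a')$. This function is non-negative and obeys the triangle inequality. The $\bar d$-length of a walk from $a$ equals the excess of that walk after $a'$ has been appended to it. If $E>0$, let
$$c(u,v):=\lceil2\ell\,\bar d(u,v)/E\rceil,\qquad L:=2\ell.$$
If $E=0$, let $L:=0$, and let $c(u,v)$ be $1$ when $\bar d(u,v)>0$ and $0$ otherwise. In both cases $c$ obeys the triangle inequality. The chosen piece has at most $\ell$ arcs and $\bar d$-length at most $E/2$, so its $c$-length is at most $L$. Conversely, a walk of $c$-length at most $L$ has $\bar d$-length at most $E$.

Lemma~\ref{lem:integer} now yields a walk from $a$ of value at least $\ell\theta=G/(19D)>g(P^*)/(76D)$. Append $a'$ to it, and replace the other piece of $P^*$ by a single arc. The resulting walk from $r$ to $r'$ has length at most $d(r,v^*)+d(v^*,r')+E=B$.
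\end{proof}

\section{Minimum Latency Submodular Cover}\label{sec:mlsc}

The algorithm and analysis in this section follow~\cite{INZ}, with the residual function of Azar and Gamzu~\cite{AG}. We include the proof because we need to control the number of arcs in the comparison walks, and because Section~\ref{sec:stoch} reuses it.

Scale the metric so that all positive distances are at least one. For a set $S$, define the residual function
$$f^S(T):=\sum_{i:\,f_i(S)<1}\frac{f_i(S\cup T)-f_i(S)}{1-f_i(S)}.$$
It is monotone and submodular. Let $q:=\lfloor\min\{n,m/\eps\}\rfloor+1$, $\rho:=76\lceil\log_2q\rceil$, and $H:=\lceil4\alpha\rho\rceil$.

\begin{algorithm}[ht]\caption{\textsf{LATENCY}}\label{alg:latency}
\begin{algorithmic}[1]
\State Visit all vertices at distance zero from $r$. Throughout, $S$ is the set of vertices visited so far.
\For{phase $j=0,1,2,\dots$}
 \State If $2^j\ge n\cdot\max_{u,v}d(u,v)$, visit all remaining vertices and stop.
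 \For{$H$ iterations}
  \State Apply Theorem~\ref{thm:sop} with $g=f^S$, $r'=r$ and $B=2^{j+1}$, and traverse the resulting walk.\label{ln:sop}
 \EndFor
\EndFor
\end{algorithmic}
\textbf{OUTPUT}: The walk traversed, with repeated vertices shortcut.
\end{algorithm}

Algorithm~\ref{alg:latency} has polynomially many phases. Let $R_j$ be the number of functions that are uncovered at the end of phase $j$, and let $R_{-1}$ be this number before phase $0$. Let $R^*_j$ be the number of functions whose cover time in an optimal solution exceeds $2^j$. The \emph{gain} of an iteration is $f^S(P)$, where $P$ is the walk that it traverses.

\begin{claim}[\cite{AG}]\label{cl:gain}
The total gain in phase $j$ is at most $\alpha R_{j-1}$.
\end{claim}
\begin{proof}
Only functions that are uncovered at the start of the phase contribute. An iteration that raises $f_i$ from $\beta$ to $\beta'<1$ receives $\frac{\beta'-\beta}{1-\beta}\le\ln\frac{1-\beta}{1-\beta'}$ from it. Since $1-\beta'\ge\eps$, these terms telescope to at most $\ln\frac1\eps$. The iteration that covers $f_i$ receives one more unit.
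\end{proof}

\begin{lemma}\label{lem:recurrence}
For every $j\ge0$, we have $R_j\le\frac14R_{j-1}+R^*_j$.
\end{lemma}
\begin{proof}
In the final phase $R_j=0$. Consider an iteration of any other phase. Take the part of the optimal path traversed by time $2^j$ and return to $r$. This is a feasible walk, and its $f^S$-value is at least $R_j-R^*_j$.

Scan this walk and shortcut each intermediate vertex that has zero marginal value with respect to the vertices kept before it. The value does not change. Every intermediate vertex that we keep adds at least $\eps$ to $f^S$, and $f^S\le m$. So the shortened walk has at most $q$ arcs. By Theorem~\ref{thm:sop}, the iteration gains at least $(R_j-R^*_j)/\rho$. Summing over the phase and using Claim~\ref{cl:gain} gives $H(R_j-R^*_j)/\rho\le\alpha R_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mlsc}]
Let \alg and \opt be the cost of the algorithm and the optimal cost, and let $\Sigma:=\sum_{j\ge0}2^jR_j$. Phase $j$ ends by time $4H\cdot2^j$, so
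$$\alg\ \le\ 4H\sum_{j\ge0}2^jR_{j-1}\ =\ 4H\,(R_{-1}+2\Sigma).$$
Every function counted in $R_{-1}$ has optimal cover time at least one, so $R_{-1}\le\opt$. Also $\sum_j2^jR^*_j\le2\,\opt$. Lemma~\ref{lem:recurrence} gives
$$\Sigma\ \le\ \tfrac14R_{-1}+\tfrac12\Sigma+2\,\opt,$$
and hence $\Sigma\le4.5\,\opt$. Therefore $\alg\le40H\cdot\opt=O(\alpha\log q)\cdot\opt$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
For Polymatroid Steiner Tree, divide the function by $k$. This gives an instance of \mlsc with $m=1$ and $\eps=1/k$. A path is a tree, and a tree can be traversed by a path of at most twice its length. \gst is the case where the function counts the groups that are met. For the two latency problems, take $\eps=1$ and $\eps=1/\max_ik_i$ respectively.
\end{proof}

\section{Stochastic Minimum Latency Submodular Cover}\label{sec:stoch}

We use the following bound on the adaptivity gap.

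\begin{theorem}[\cite{BSZ}]\label{thm:gap}
Let $X_v$, $v\in V$, be independent random elements of a finite set $\Delta$, and let $f$ be a monotone submodular function on $\Delta$ with $f(\emptyset)=0$. Let $\mathcal C$ be a prefix-closed family of sequences of vertices. If an adaptive strategy always probes a sequence $T\in\mathcal C$, then $\Ex[f(X_T)]\le2\max_{T'\in\mathcal C}\Ex[f(X_{T'})]$.
\end{theorem}

Set $\rho:=76\lceil\log_2(n+1)\rceil$, $H:=\lceil16\alpha\rho\rceil$ and $\eta:=1/(48\rho)$. We run Algorithm~\ref{alg:latency}, where $S\subseteq\Delta$ now denotes the set of observed values. In each iteration, let $U$ be the number of uncovered functions and define
$$F(T):=\Ex\big[f^S(X_T)\mid\text{history}\big],\qquad T\subseteq V.$$
Given the history, the visited vertices have fixed values and the others keep their independent distributions. We draw $O((n+\log\frac1\eta)/\eta^2)$ independent samples from this product distribution, and let $\hat F(T)$ be the sample average of $f^S(X_T)$. The function $\hat F$ is monotone and submodular, and we use $g=\hat F$ in Line~\ref{ln:sop}.

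The quantities $R_j$ and $R^*_j$ are now random. We define them by running our policy and an optimal policy on the same realization.

\begin{lemma}\label{lem:stoch}
For every $j\ge0$, we have $\Ex[R_j]\le\frac14\Ex[R_{j-1}]+\Ex[R^*_j]$.
\end{lemma}
\begin{proof}
In the final phase $R_j=0$. Fix an iteration of any other phase and condition on the history. Let $F^*$ be the maximum of $F$ over feasible walks. Let $\mathcal C$ consist of the sequences that can be visited from $r$ within time $2^j$. The optimal policy, stopped at that time, is an adaptive strategy for $\mathcal C$. The $f^S$-value of its observations is at least $U-R^*_j$. Every sequence in $\mathcal C$ extends to a feasible closed walk, so Theorem~\ref{thm:gap} gives
$$F^*\ \ge\ \tfrac12\,\Ex[U-R^*_j\mid\text{history}].$$

Since $0\le f^S\le U$, Hoeffding's inequality and a union bound show that with probability at least $1-\eta$ we have $|\hat F(T)-F(T)|\le\eta U$ for all $T\subseteq V$. In that event, the chosen walk $P$ has $F(P)\ge F^*/\rho-2\eta U$. As $F^*\le U$, the conditional expected gain is at least $F^*/\rho-3\eta U$.

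We now remove the conditioning and use $R_j\le U\le R_{j-1}$. Claim~\ref{cl:gain} holds for every realization, so
$$H\Big(\frac{\Ex[R_j]-\Ex[R^*_j]}{2\rho}-3\eta\,\Ex[R_{j-1}]\Big)\ \le\ \alpha\,\Ex[R_{j-1}].$$
The lemma follows because $2\alpha\rho/H+6\rho\eta\le\frac14$.
\end{proof}

The other inequalities in the proof of Theorem~\ref{thm:mlsc} hold for every realization. Taking expectations there, and using Lemma~\ref{lem:stoch} in place of Lemma~\ref{lem:recurrence}, gives $\Ex[\alg]\le40H\cdot\Ex[\opt]$. This proves Theorem~\ref{thm:stoch}.

\section{Conclusion}

We have shown that the logarithmic guarantee of Recursive Greedy can be attained in polynomial time. This removes the loss due to tree embeddings from \mlsc and Group Steiner Tree. We have not tried to optimize the exponent in the running time, which is large.

Two questions remain open. The first is whether the last doubly logarithmic factor can be saved in polynomial time, which would give the optimal ratio $O(\log^2k/\log\log k)$ for Group Steiner Tree. The second is whether the search algorithm extends from walks to arborescences, as would be needed for Directed Steiner Tree.

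\end{document}
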